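\documentclass[reqno,centertags,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbN}{{\mathbb{N}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\bbQ}{{\mathbb{Q}}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbH}{{\mathbb{H}}}
\newcommand{\calH}{{\mathcal{H}}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\sing}{\mathrm{sing}}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ca}{cap}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}
\title{Clock Behavior of Fekete Points on General Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

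\begin{abstract}
We determine the microscopic arrangement of Fekete points without smoothness assumptions. For any planar continuum, the $n$ Fekete points, magnified by $n$ about $x$, approach an arithmetic progression for almost every $x$ with respect to the absolutely continuous part of the equilibrium measure, and for almost no $x$ with respect to its singular part. The positive statement also holds for compact subsets of rectifiable curves. For subsets of the line we give a necessary and sufficient condition at each point. On a quasicircle, consecutive Fekete points bound arcs of equilibrium measure comparable to $1/n$, and asymptotic to $1/n$ if the curve is asymptotically conformal.
\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\bbC$ be a compact set of positive logarithmic capacity, let $\Omega$ be the unbounded component of $\bbC\setminus K$, and let $\omega$ be the equilibrium measure of $K$. The Green function is
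\[
g(z)=\int\log|z-t|\,d\omega(t)-\log\ca K,\qquad z\in\bbC .
\]
We split $\omega=\omega_\ac+\omega_\sing$, where $\omega_\ac$ vanishes on all sets of zero length (one-dimensional Hausdorff measure $\calH^1$) and $\omega_\sing$ is carried by such a set. Whenever the limit exists, we put
\[
\theta(x)=\lim_{r\downarrow0}\frac{\omega(B(x,r))}{2r}.
\]

An $n$th \emph{Fekete set} is a set $\{z_1,\dots,z_n\}\subset K$ that maximizes $\prod_{j<k}|z_j-z_k|$. It is a ground state of $n$ logarithmically repelling charges on $K$. It need not be unique, so we fix an arbitrary choice, $F_n$, for each $n\ge2$, and write
\[
Q_n(z)=\prod_{\lambda\in F_n}(z-\lambda),\qquad
\ell_{n,\lambda}(z)=\frac{Q_n(z)}{Q_n'(\lambda)(z-\lambda)}\quad(\lambda\in F_n).
\]

It is classical that the normalized counting measures of $F_n$ tend to $\omega$ for every $K$ (see \cite{AB}). Much less is known about the gaps between neighboring points. For a circle the points are equally spaced, and for an interval Stieltjes expressed them through the zeros of a Jacobi polynomial (see \cite[\S6.7]{Szego}). Asymptotics precise enough to determine the gaps were found by Pommerenke \cite{Pom67} for analytic Jordan curves, and by Korevaar and Kortram \cite{KK} for sufficiently smooth ones. Estimates for the gaps under weaker regularity assumptions are due to K\"ovari and Pommerenke \cite{KP} and K\"ovari \cite{Kov}. For rough sets, such as quasicircles, there are discrepancy bounds \cite{AB}, but they are too coarse to see a single gap. For charges on the line in a regular external field, Sandier and Serfaty \cite{SS} and Lebl\'e \cite{Leb} proved convergence to a lattice after averaging over the base point.

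Here we settle the question of when the charges form a lattice near a given point: almost everywhere for all continua, and at every point for all subsets of the line. We borrow our terminology from the corresponding problem for zeros of orthogonal polynomials (see, e.g., \cite{ALS,ELS,LS,Totik}). Convergence of discrete subsets of $\bbC$ will always mean vague convergence of their counting measures.

\begin{definition}\label{def:clock}
The Fekete points have \emph{clock behavior} at $x\in K$, with \emph{step} $d\in\bbC\setminus\{0\}$, if there is a bounded sequence $\lambda_n\in n(F_n-x)$ such that
\[
n(F_n-x)-\lambda_n\longrightarrow d\,\bbZ\qquad\text{as }n\to\infty .
\]
\end{definition}

Our basic hypothesis concerns a single point. Let $\bbH$ be the upper half-plane. The \emph{rate} of a holomorphic map $\varphi:\bbH\to\Omega$ is
\[
\alpha(\varphi)=\lim_{y\downarrow0}\frac{g(\varphi(iy))}{y}\in(0,\infty].
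\]
The limit always exists (see Section 2). If $|\tau|=1$, a \emph{side} at $x$ in the direction $\tau$ is a univalent map $\varphi:\bbH\to\Omega$ with $\varphi(w)=x+\tau w+o(|w|)$ as $w\to0$ nontangentially.

\begin{definition}\label{def:conformal}
We call $x\in K$ a \emph{conformal point} if there are $\tau$ with $|\tau|=1$ and finite numbers $\alpha_+>0$, $\alpha_-\ge0$ with the following properties.\\
$(i)$ As $z\to0$, $g(x+\tau z)\le G(z)+o(|z|)$, where
\begin{equation}\label{eq:G}
G(z)=\max\{\alpha_+\Ima z,\,-\alpha_-\Ima z\}.
\end{equation}
$(ii)$ There is a side at $x$ in the direction $\tau$ with rate $\alpha_+$. If $\alpha_->0$, there is also a side at $x$ in the direction $-\tau$ with rate $\alpha_-$.
\end{definition}

\begin{remark}
Points of a $C^2$ Jordan curve are conformal with $\alpha_-=0$. Interior points of a $C^2$ arc are conformal, and $\alpha_\pm$ are the two normal derivatives of $g$. In general, $K$ may be totally disconnected, or have infinite length, in every neighborhood of a conformal point.
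\end{remark}

Our first theorem is proved in Section 3.

\begin{theorem}\label{thm:point}
Let $x$ be a conformal point of $K$. Then $\theta(x)=(\alpha_++\alpha_-)/2\pi$, and the Fekete points have clock behavior at $x$ with step $\tau/\theta(x)$. Moreover, if $z_n\in F_n$ and $z_n-x=O(1/n)$, then
\[
\lim_{n\to\infty}\ell_{n,z_n}\Big(z_n+\frac{\tau z}{n}\Big)
=e^{i(\alpha_--\alpha_+)z/2}\,\frac{\sin(\pi\theta(x)z)}{\pi\theta(x)z}
\]
locally uniformly in $z\in\bbC$.
\end{theorem}

For large classes of sets the hypothesis holds almost everywhere, and there is a converse. This is the content of the next two theorems, proved in Section 4.

\begin{theorem}\label{thm:ae}
$(i)$ Suppose that $K$ is connected, or that $K$ is contained in a rectifiable curve. Then $\omega_\ac$-almost every $x$ is a conformal point. In particular, the Fekete points have clock behavior at $\omega_\ac$-almost every $x$, with a step of length $1/\theta(x)$.

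$(ii)$ Suppose that $K$ is connected. Then clock behavior fails at every $x$ with $\limsup_{r\downarrow0}\omega(B(x,r))/r=\infty$, and hence at $\omega_\sing$-almost every $x$.
\end{theorem}

\begin{remark}
Thus the Fekete points of a continuum have clock behavior $\omega$-almost everywhere if and only if $\omega$ is absolutely continuous with respect to length. Part $(i)$ is false for arbitrary compact sets; see Remark \ref{rem:dust}.
\end{remark}

\begin{theorem}\label{thm:real}
Let $K\subset\bbR$ and $x\in K$. The following are equivalent.\\
$(i)$ The Fekete points have clock behavior at $x$.\\
$(ii)$ $g(x+iy)=O(y)$ as $y\downarrow0$.\\
$(iii)$ $g(x)=0$ and $\omega(B(x,r))=O(r)$ as $r\downarrow0$.\\
In this case $\theta(x)=\lim_{y\downarrow0}g(x+iy)/(\pi y)>0$ and the step is $1/\theta(x)$. The conditions hold at Lebesgue almost every $x\in K$.
\end{theorem}

On curves, the method also gives results that are uniform over all gaps, provided gaps are measured by $\omega$. For connected $K$, let $\psi$ be a conformal map of $\{|w|>1\}$ onto $\Omega$ with $\psi(\infty)=\infty$. If $K$ is a Jordan curve, write $F_n=\{\psi(e^{it_{n,j}})\}_{j=1}^n$ with
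\[
t_{n,1}<\dots<t_{n,n}<t_{n,n+1}=t_{n,1}+2\pi .
\]
The $j$th arc between Fekete points has equilibrium measure $(t_{n,j+1}-t_{n,j})/2\pi$. A quasicircle is \emph{asymptotically conformal} if
\begin{equation}\label{eq:asconf}
(|w|-1)\,\psi''(w)/\psi'(w)\to0\qquad\text{as }|w|\downarrow1 .
\end{equation}
This class contains all $C^1$ Jordan curves, as well as some curves of infinite length \cite[Chapter 11]{PomBook}. In Section 5 we prove

\begin{theorem}\label{thm:quasi}
If $K$ is a quasicircle, there is a constant $C$ such that
\begin{equation}\label{eq:twosided}
C^{-1}\le n(t_{n,j+1}-t_{n,j})\le C\qquad\text{for all $n$ and $j$}.
\end{equation}
If $K$ is asymptotically conformal, then
\begin{equation}\label{eq:uniform}
\lim_{n\to\infty}\ \max_{1\le j\le n}\big|n(t_{n,j+1}-t_{n,j})-2\pi\big|=0 .
\end{equation}
\end{theorem}

\begin{remark}
Upper bounds on $\ell_{n,\lambda}$, and the separation of points that follows from them, are standard (cf.\ \cite{KP}). The main new ingredient is a lower bound on $Q_n$ at the microscopic scale that loses no power of $n$ (Lemma \ref{lem:key}). We obtain it by treating $1/Q_n$, which is the Cauchy transform of a measure on $F_n$, as a function of the second kind. The technique of controlling such a transform away from the support first, and then carrying the bound to the whole rescaled plane, was used for Christoffel--Darboux kernels by Breuer, Last and Simon \cite{BLS}. Identifying a scaling limit as an entire function of exponential type is Lubinsky's method \cite{Lub}, and the differential equation by which we identify it is Stieltjes' device.
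\end{remark}

Section 2 collects the classical facts that we use. Section 3 contains the lower bound, the analysis of scaling limits, and the proof of Theorem \ref{thm:point}. Sections 4 and 5 apply the lemmas of Section 3 to the remaining theorems.


\section{Preliminaries}

We begin with potential theory, for which we refer to \cite{Ran}. The function $g$ is nonnegative and subharmonic on $\bbC$, with $\Delta g=2\pi\omega$. It is harmonic off $K$ and positive on $\Omega$. It vanishes on the bounded components of $\bbC\setminus K$, and on $K$ outside a polar set; polar sets have zero length. If $K$ is connected, then $g$ is continuous, $g=0$ on $K$, and $g(\psi(w))=\log|w|$. Jensen's formula reads
\[
\frac1{2\pi}\int_0^{2\pi}g(x+re^{it})\,dt=g(x)+\int_0^r\frac{\omega(B(x,s))}{s}\,ds .
\]
On $B(x,r/2)$, $g$ is at most three times this mean. Therefore
\begin{equation}\label{eq:lip}
g(x+z)=O(|z|)\quad\Longleftrightarrow\quad g(x)=0\ \text{ and }\ \omega(B(x,r))=O(r).
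\end{equation}

A nonnegative harmonic function on $\bbH$ has the form
\[
h(w)=\Ima w\,\Big(c+\int|t-w|^{-2}\,d\nu(t)\Big)
\]
with $c\ge0$ and $\nu\ge0$. Hence
\begin{equation}\label{eq:mono}
h(iy)/y\ \text{ is a nonincreasing function of }y>0 .
\end{equation}
In particular, the rate $\alpha(\varphi)$ is well defined. If $\alpha=\lim_{y\downarrow0}h(iy)/y$ is finite, then $\int t^{-2}d\nu<\infty$. Dominated convergence then gives $h(rw)/r\to\alpha\Ima w$ as $r\downarrow0$, locally uniformly in $\bbH$. Now let $\varphi$ be a side at $x$ in the direction $\tau$, with finite rate. The univalent maps $w\mapsto(\varphi(rw)-x)/(r\tau)$ tend to the identity on $\bbH$, and so do their inverses. Taking $h=g\circ\varphi$, we get
\begin{equation}\label{eq:side}
g(x+r\tau z)/r\to\alpha(\varphi)\Ima z\quad\text{as $r\downarrow0$, locally uniformly in }\bbH .
\end{equation}

We turn to Fekete points. Moving one point $\lambda\in F_n$ to $\zeta\in K$ multiplies the product of distances by $|\ell_{n,\lambda}(\zeta)|$. So $|\ell_{n,\lambda}|\le1$ on $K$, that is,
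\begin{equation}\label{eq:exchange}
|Q_n(\zeta)|\le|Q_n'(\lambda)|\,|\zeta-\lambda|\qquad(\zeta\in K,\ \lambda\in F_n).
\end{equation}
The Bernstein--Walsh inequality gives
\begin{equation}\label{eq:BW}
|\ell_{n,\lambda}(z)|\le e^{ng(z)}\qquad(z\in\bbC).
\end{equation}
If $\lambda\in F_n\cap\overline{B}(x,r)$, then Jensen's formula on $B(\lambda,4r)$ bounds the number of zeros of $\ell_{n,\lambda}$ in $\overline{B}(\lambda,2r)$. Since $\ell_{n,\lambda}(\lambda)=1$, we obtain
\begin{equation}\label{eq:count}
\#\big(F_n\cap\overline{B}(x,r)\big)\le1+2n\sup_{\overline{B}(x,5r)}g .
\end{equation}
The only global information we need is the classical limit
\begin{equation}\label{eq:macro}
\frac1n\log\frac{|Q_n(z)|}{\max_K|Q_n|}\to g(z)\quad\text{locally uniformly in }\Omega
\end{equation}
(see \cite[\S5.5]{Ran}).

Finally, let $\chi$ be univalent on $\bbH$ with
\begin{equation}\label{eq:normal}
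|\chi(i)|\le A,\qquad A^{-1}\le|\chi'(i)|\le A .
\end{equation}
If $\Ima w\ge1$ and $u=(w-i)/(w+i)$, then $1-|u|^2\ge4(1+|w|)^{-2}$. Koebe's growth and distortion theorems \cite[Chapter 1]{PomBook} therefore bound $|\chi(w)|$ and $1/|\chi'(w)|$ by a power of $2+|w|$. With the one-quarter theorem, this gives a constant $C=C(A)$ such that
\begin{equation}\label{eq:koebe}
|\chi(w)|\le(2+|w|)^C,\qquad
\chi(B(w,\rho))\supset B\big(\chi(w),\rho(2+|w|)^{-C}\big)
\end{equation}
whenever $\Ima w\ge1$ and $0<\rho\le1$.


\section{Proof of Theorem \ref{thm:point}}

We start with a lemma about a single polynomial. Its point is that the constant depends neither on the degree nor on $Y$.

\begin{lemma}\label{lem:key}
Let $A\ge1$, $p\in\bbN$, $\kappa\ge1/A$ and $Y\ge2$. Let $Q$ be a nonconstant polynomial with $Q(0)=1$ and simple zeros, whose zero set $Z$ satisfies
\begin{equation}\label{eq:key1}
|\lambda Q'(\lambda)|\ge1\quad(\lambda\in Z),\qquad
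\#\big(Z\cap\overline{B}(0,t)\big)\le At^p\quad(t\ge1).
\end{equation}
Let $\chi:\bbH\to\bbC\setminus Z$ be univalent and satisfy \eqref{eq:normal}, and suppose that
\begin{equation}\label{eq:key2}
\log|Q(\chi(iy))|\ge\kappa y\qquad(Y\le y\le2Y).
\end{equation}
Then there is a constant $C=C(A,p)$ such that
\begin{align}
|Q(z)|&\ge\min\{1,\dist(z,Z)\}\,(2+|z|)^{-C}&&(z\in\bbC),\label{eq:keya}\\
\log|Q(\chi(iy))|&\ge\kappa(y-1)-C\log(2+y)&&(1\le y\le Y).\label{eq:keyb}
\end{align}
\end{lemma}

\begin{proof}
All constants in this proof depend only on $A$ and $p$. Call $s\in[1,Y]$ \emph{good} if $|Q(\chi(iy))|\ge1$ for $s\le y\le2s$. By \eqref{eq:key2}, $Y$ is good. We derive two estimates from a good $s$, and then use them to find a good $s$ of bounded size.

Let $s$ be good. Put $m=p+1$ and
\[
a_k=\chi\big(is(1+k/m)\big)\quad(1\le k\le m),\qquad W(z)=\prod_{k=1}^m(z-a_k).
\]
By \eqref{eq:koebe} and univalence, $|a_k|\le(2+s)^C$, while $\dist(a_k,Z)$ and $|a_k-a_l|$, $l\ne k$, are at least $(2+s)^{-C}$. Since $1+|\lambda|\le1+|a_k|+|\lambda-a_k|$, it follows, with a larger $C$, that
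\[
|W'(a_k)|\ge(2+s)^{-C},\qquad |W(\lambda)|\ge(2+s)^{-C}(1+|\lambda|)^m\quad(\lambda\in Z).
\]
Expanding $1/(QW)$ in partial fractions, we have
\[
\frac1{Q(z)}=\sum_{k=1}^m\frac{W(z)}{Q(a_k)W'(a_k)(z-a_k)}
+\sum_{\lambda\in Z}\frac{W(z)}{Q'(\lambda)W(\lambda)(z-\lambda)} .
\]
In the first sum $|Q(a_k)|\ge1$. In the second, \eqref{eq:key1} gives
\[
\frac1{|Q'(\lambda)||z-\lambda|}\le\frac{|\lambda|}{|z-\lambda|}\le1+\frac{|z|}{\dist(z,Z)},
\qquad \sum_{\lambda\in Z}(1+|\lambda|)^{-m}\le C .
\]
Hence
\begin{equation}\label{eq:first}
|Q(z)|\ge\min\{1,\dist(z,Z)\}\,(2+s+|z|)^{-C}\qquad(z\in\bbC).
\end{equation}

Take $z=\chi(w)$ with $\Ima w\ge1$, and note that $|w+i(s+1)|\ge\max\{|w|,s+2\}$. By \eqref{eq:first} and \eqref{eq:koebe}, there is a constant $C_1>0$ such that
\[
h(w)=\log|Q(\chi(w))|+C_1\log|w+i(s+1)|
\]
is nonnegative for $\Ima w\ge1$. This function is harmonic on $\bbH$, and $h(iY)\ge\kappa Y$. Applying \eqref{eq:mono} to $h(\cdot+i)$, we get $h(iy)\ge\kappa(y-1)$ for $1\le y\le Y$. In other words,
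\begin{equation}\label{eq:second}
\log|Q(\chi(iy))|\ge\kappa(y-1)-C_1\log(y+s+1)\qquad(1\le y\le Y).
\end{equation}

Choose $s_0\ge2$ so that $(s/2-1)/A\ge C_1\log(2s+1)$ for all $s\ge s_0$. If $s\ge s_0$ is good, then \eqref{eq:second} shows that $s/2$ is good. Starting from $Y$ and halving as long as necessary, we reach a good $s\le s_0$. For this $s$, \eqref{eq:first} and \eqref{eq:second} give \eqref{eq:keya} and \eqref{eq:keyb}.
\end{proof}

We shall rescale $K$ in several ways, so we set up a common language. A \emph{blow-up} is a sequence of maps $T_n(z)=x_n+r_nz$, with $x_n\in K$ and $r_n\in\bbC\setminus\{0\}$, where $n$ runs through an infinite set of positive integers. We write
\[
K_n=T_n^{-1}(K),\qquad\Lambda_n=T_n^{-1}(F_n),\qquad G_n=n\,g\circ T_n .
\]
The blow-up is \emph{tame} if $G_n(z)\le A(1+|z|)^p$ for all $n$ and $z$, with fixed $A$ and $p\in\bbN$. By \eqref{eq:count}, a tame blow-up satisfies, with a larger $A$,
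\begin{equation}\label{eq:polycount}
\#\big(\Lambda_n\cap\overline{B}(0,t)\big)\le At^p\qquad(t\ge1).
\end{equation}
An \emph{approach} with rate $\alpha$ and \emph{profile} $\chi$ is a sequence of univalent maps $\varphi_n:\bbH\to\Omega$ with two properties. First, $\varphi_n$ converges locally uniformly to a map $\varphi:\bbH\to\Omega$ with $\alpha(\varphi)=\alpha$. Second, the maps
\[
\chi_n(w)=T_n^{-1}\big(\varphi_n(w/n)\big)
\]
converge locally uniformly on $\bbH$ to the univalent map $\chi$.

\begin{lemma}\label{lem:lower}
Suppose that a blow-up satisfies \eqref{eq:polycount} and has an approach with rate $\alpha\in(0,\infty]$. Let $\zeta_n\in K_n\setminus\Lambda_n$ be bounded, and put $P_n=(Q_n\circ T_n)/Q_n(T_n\zeta_n)$. Then there is a constant $C$ such that, for all large $n$,
\begin{equation}\label{eq:lowa}
|P_n(z)|\ge\min\{1,\dist(z,\Lambda_n)\}\,(2+|z|)^{-C}\qquad(z\in\bbC),
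\end{equation}
and, for every $y>1$,
\begin{equation}\label{eq:lowb}
\liminf_{n\to\infty}\log|P_n(\chi_n(iy))|\ge\alpha(y-1)-C\log(2+y).
\end{equation}
\end{lemma}

\begin{proof}
Let $\min\{1,\alpha/2\}\le\kappa<\alpha$. Choose $\delta>0$ with $g(\varphi(iy))>\kappa y$ for $\delta\le y\le2\delta$. For large $n$, the points $\varphi_n(iy)$ with $\delta\le y\le2\delta$ lie in a fixed compact subset of $\Omega$. Since $T_n\zeta_n\in K$, \eqref{eq:macro} gives
\[
\log|P_n(\chi_n(iy))|\ge\kappa y\qquad(n\delta\le y\le2n\delta)
\]
for large $n$. Apply Lemma \ref{lem:key} to the polynomial $P_n(\cdot+\zeta_n)$ and the map $\chi_n-\zeta_n$, with $Y=n\delta$. The first condition in \eqref{eq:key1} is \eqref{eq:exchange}. The other hypotheses hold with a value of $A$ that is independent of $n$ and $\kappa$. This proves \eqref{eq:lowa}, and it proves \eqref{eq:lowb} with $\kappa$ in place of $\alpha$. Now let $\kappa\uparrow\alpha$.
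\end{proof}

Given a bounded sequence $\lambda_n\in\Lambda_n$ in a tame blow-up, we put $f_n=\ell_{n,T_n\lambda_n}\circ T_n$. By \eqref{eq:BW}, $|f_n|\le e^{G_n}$. So every subsequence has a further subsequence along which
\begin{equation}\label{eq:sublimit}
\lambda_n\to\lambda_*,\qquad f_n\to f\ \text{ locally uniformly in }\bbC .
\end{equation}
Here $f(\lambda_*)=1$. We put $S(z)=(z-\lambda_*)f(z)$ and denote the zero set of $S$ by $\Lambda$.

\begin{lemma}\label{lem:limit}
Suppose that a tame blow-up has an approach with rate $\alpha$ and profile $\chi$.

$(a)$ The sequence $\dist(0,\Lambda_n)$ is bounded.

$(b)$ Along any subsequence as in \eqref{eq:sublimit}, $\Lambda_n\to\Lambda$. The zeros of $S$ are simple, and there are at least two of them. Moreover, for some $C$,
\begin{equation}\label{eq:Sa}
|S(z)|\ge\min\{1,\dist(z,\Lambda)\}\,(2+|z|)^{-C}\qquad(z\in\bbC),
\end{equation}
and
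\begin{equation}\label{eq:Sb}
\liminf_{y\to\infty}\frac{\log|S(\chi(iy))|}{y}\ge\alpha .
\end{equation}
\end{lemma}

\begin{proof}
$(a)$ Suppose that $\dist(0,\Lambda_n)\to\infty$ along a subsequence, and use Lemma \ref{lem:lower} with $\zeta_n=0$. By \eqref{eq:lowa}, a further subsequence of $1/P_n$ converges locally uniformly to an entire function of polynomial growth. This polynomial equals $1$ at the origin and, by Hurwitz's theorem, has no zeros. So $P_n\to1$, which contradicts \eqref{eq:lowb} for large $y$.

$(b)$ Let $\lambda\ne\lambda'$ be points of $\Lambda_n$ in a fixed disc. The polynomial $\ell_{n,T_n\lambda}\circ T_n$ equals $1$ at $\lambda$ and $0$ at $\lambda'$. By \eqref{eq:BW} and tameness, its derivative on the disc is bounded independently of $n$ and $\lambda$. So $|\lambda-\lambda'|$ is bounded below. The functions $S_n(z)=(z-\lambda_n)f_n(z)$ have zero sets $\Lambda_n$ and converge to $S\not\equiv0$. By Hurwitz's theorem, the zeros of $S$ are simple and $\Lambda_n\to\Lambda$.

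We claim that, along a further subsequence, there are $\zeta_n\in K_n$ with $\zeta_n\to\zeta\in\bbC\setminus\Lambda$. If not, each compact subset of $\bbC\setminus\Lambda$ misses $K_n$ for large $n$. A subsequence of $G_n$ then converges locally uniformly on $\bbC\setminus\Lambda$ to a harmonic function $H$ with $0\le H(z)\le A(1+|z|)^p$. Its singularities are removable, so $H$ is constant by Liouville's theorem. On the other hand, \eqref{eq:mono} gives
\[
G_n(\chi_n(iy))=n\,g(\varphi_n(iy/n))\ge y\,g(\varphi_n(i))\qquad(0<y\le n).
\]
So $H(\chi(iy))\ge y\,g(\varphi(i))$ for all but countably many $y>0$. Since $g(\varphi(i))>0$, this is a contradiction, and the claim follows.

For these $\zeta_n$ we have $P_n=S_n/S_n(\zeta_n)\to S/S(\zeta)$, so Lemma \ref{lem:lower} yields \eqref{eq:Sa} and \eqref{eq:Sb}. If $\lambda_*$ were the only zero of $S$, then \eqref{eq:Sa} would make $1/f$ a polynomial without zeros, so that $S(z)=z-\lambda_*$. By \eqref{eq:koebe} we would have $\log|S(\chi(iy))|\le C\log y$ for large $y$, contradicting \eqref{eq:Sb}.
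\end{proof}

When the Green function becomes flat, the limit can be computed.

\begin{lemma}\label{lem:flat}
Let $G$ be as in \eqref{eq:G}, with $\alpha_+>0$ and $\alpha_-\ge0$. Suppose that a tame blow-up satisfies $G_n\le G+o(1)$ uniformly on compact sets, and has an approach with rate $\alpha_+$ and profile $w\mapsto w$. If $\alpha_->0$, suppose that it also has an approach with rate $\alpha_-$ and profile $w\mapsto-w$. Put
\begin{equation}\label{eq:sigmabeta}
\sigma=\frac{\alpha_++\alpha_-}2,\qquad\beta=\frac{\alpha_--\alpha_+}2 .
\end{equation}
Then, for every bounded sequence $\lambda_n\in\Lambda_n$,
\[
\Lambda_n-\lambda_n\to\frac\pi\sigma\,\bbZ,\qquad
f_n(\lambda_n+z)\to e^{i\beta z}\,\frac{\sin\sigma z}{\sigma z}\quad\text{locally uniformly}.
\]
\end{lemma}

\begin{proof}
It suffices to identify the limit along a subsequence as in \eqref{eq:sublimit}. Every $\lambda\in\Lambda$ is a limit of points of $\Lambda_n$, and the rescaled Lagrange polynomials of these points converge to
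\[
f_\lambda(z)=\frac{S(z)}{S'(\lambda)(z-\lambda)} .
\]
Hence
\begin{equation}\label{eq:flambda}
|f_\lambda|\le e^{G},\qquad f_\lambda(\lambda)=1\qquad(\lambda\in\Lambda).
\end{equation}

We first show that $\Lambda\subset\bbR$. Each compact subset of $\bbH$ lies, for large $n$, in $\chi_n(\bbH)$, where $\chi_n$ comes from the first approach. Since $\chi_n(\bbH)$ misses $K_n$, we get $\Lambda\cap\bbH=\emptyset$. If $\alpha_->0$, the second approach excludes the lower half-plane in the same way. Suppose that $\alpha_-=0$ and that $\lambda\in\Lambda$ has $\Ima\lambda<0$. By \eqref{eq:flambda} and the maximum principle, $f_\lambda\equiv1$. This is impossible, because $\Lambda$ has at least two points.

Thus $S$ is of exponential type and has only real zeros. By Hadamard's theorem,
\[
S(z)=c\,e^{ibz}R(z),
\]
where $c\ne0$, $b\in\bbR$, and the entire function $R$ is real on $\bbR$. For $\lambda\in\Lambda$, \eqref{eq:flambda} shows that the real function
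\[
t\mapsto\frac{R(t)}{R'(\lambda)(t-\lambda)}
\]
attains its maximum over $\bbR$ at $t=\lambda$. Its derivative there vanishes, which means that $R''(\lambda)=0$. The zeros of $R$ are simple, so $q=R''/R$ is entire. Since $R$ has finite order, Nevanlinna's lemma on the logarithmic derivative \cite{Hay} says that the mean of $\log^+|q|$ over $|z|=r$ is $O(\log r)$. Hence $q$ is a polynomial.

The function $h(z)=\alpha_+\Ima z-\log|f(z)|$ is nonnegative and harmonic on $\bbH$, and $h(iy)\le h(i)y$ for $y\ge1$ by \eqref{eq:mono}. Its derivatives of order $k$ at $iy$ are $O(h(iy)y^{-k})$. So $f'/f$ and $(f'/f)'$ are bounded on the ray $\{iy:y\ge1\}$. Since
\[
\frac{R'}{R}=\frac{f'}{f}+\frac1{z-\lambda_*}-ib,\qquad q=\Big(\frac{R'}{R}\Big)'+\Big(\frac{R'}{R}\Big)^2,
\]
$q$ is bounded on this ray. It is therefore a real constant. As $R$ solves $R''=qR$ and has two real zeros, $q=-a^2$ for some $a>0$. We conclude that
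\[
f(\lambda_*+z)=e^{ibz}\,\frac{\sin az}{az}.
\]

In particular, $y^{-1}\log|S(\pm iy)|\to a\mp b$ as $y\to\infty$. By \eqref{eq:flambda}, $a\mp b\le\alpha_\pm$. By \eqref{eq:Sb}, $a-b\ge\alpha_+$. Finally, $a+b\ge\alpha_-$ follows from \eqref{eq:Sb} for the second approach if $\alpha_->0$, and from \eqref{eq:Sa} if $\alpha_-=0$. So $a=\sigma$ and $b=\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:point}]
Take $T_n(z)=x+\tau z/n$. Condition $(i)$ of Definition \ref{def:conformal} gives $G_n\le G+o(1)$ uniformly on compact sets. Since $g$ is locally bounded and grows logarithmically, it also gives $g(x+z)\le C|z|$ on all of $\bbC$. So the blow-up is tame. The sides in condition $(ii)$, taken as constant sequences, are approaches with rates $\alpha_\pm$ and profiles $w\mapsto\pm w$. Lemmas \ref{lem:limit}$(a)$ and \ref{lem:flat} now give the theorem, with $\sigma/\pi$ in place of $\theta(x)$.

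It remains to compute $\theta(x)$. The functions $g(x+r\tau z)/r$ are locally uniformly bounded. As $r\downarrow0$ they converge to $G$ off the real axis: this follows from \eqref{eq:side}, except in the lower half-plane when $\alpha_-=0$, where it follows from $(i)$. So their Laplacians converge vaguely to $\Delta G$, which is $\alpha_++\alpha_-$ times Lebesgue measure on $\bbR$. Evaluating on the unit disc gives $2\pi\omega(B(x,r))/r\to2(\alpha_++\alpha_-)$. Hence $\theta(x)=\sigma/\pi$.
\end{proof}


\section{Proofs of Theorems \ref{thm:ae} and \ref{thm:real}}

Call $x\in K$ a \emph{cone point} if it is a vertex of an open triangle contained in $\Omega$. We use four known results.

\smallskip
(A) \emph{Differentiation on curves} (see \cite{Mat}). Let $\Gamma$ be a rectifiable curve. For $\calH^1$-almost every $x\in\Gamma$ there is a line $L_x$ through $0$ such that $\dist(z-x,L_x)=o(|z-x|)$ as $z\to x$ in $\Gamma$, and such that the measures $r^{-1}\omega(x+r\,\cdot)$ converge vaguely to $\theta(x)\calH^1|_{L_x}$ as $r\downarrow0$. Here $\theta(x)\in[0,\infty)$ is the Radon--Nikodym derivative of $\omega$ with respect to $\calH^1|_\Gamma$.

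(B) \emph{The F.\ and M.\ Riesz theorem} (see \cite[Chapter 6]{PomBook}). If $D$ is a Jordan domain with rectifiable boundary, then $\calH^1$-almost every point of $\partial D$ corresponds to a point at which the Riemann map onto $D$ has a finite nonzero angular derivative.

(C) \emph{The theorem of McMillan, Makarov and Pommerenke} (see \cite[Chapter VI]{GM}). If $K$ is connected, there is a Borel set of zero length outside which $\omega$-almost every point is a cone point.

(D) \emph{Beurling's estimate} (see \cite[Chapter III]{GM}). If $K$ is connected, $z\in K$, $0<\rho<\frac12\diam K$ and $0<\varepsilon<1$, then
\[
\sup_{B(z,\varepsilon\rho)}g\le C\sqrt{\varepsilon}\,\sup_{B(z,\rho)}g
\]
with an absolute constant $C$.

\begin{proof}[Proof of Theorem \ref{thm:ae}]
$(i)$ We begin with the usual construction of Lipschitz subdomains. Let $\mathcal V$ be the family of open triangles with one vertex at $0$ and the other two in $\bbQ+i\bbQ$. For $V\in\mathcal V$, fix a disc $B(v,2\varepsilon)\subset V$. For $b\in\bbQ+i\bbQ$, put
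\[
E=\{x\in K\cap B(b,\varepsilon):x+V\subset\Omega\},\qquad D=\bigcup_{x\in E}(x+V).
\]
Each of these triangles contains $B(b+v,\varepsilon)$. So, if $E\ne\emptyset$, the bounded domain $D$ is starlike with respect to every point of that disc, and $\partial D$ is a Lipschitz graph in polar coordinates about $b+v$. Also $D\subset\Omega$ and $E\subset\partial D$. There are countably many such domains.

Let $N$ be a set of zero length that contains $\{x\in K:g(x)>0\}$, the points where these graphs are not differentiable, and the exceptional sets in (A) and (B) for all the curves $\partial D$. If $K$ lies in a rectifiable curve $\Gamma$, we also include in $N$ the exceptional set in (A) for $\Gamma$.

If $x\in E\setminus N$, then as $r\downarrow0$ the domains $(D-x)/r$ converge to an open half-plane that is bounded by $L_x$ and contains $V$. By (B), a suitably normalized conformal map of $\bbH$ onto $D$ is a side at $x$ in some direction $\tau$, and the half-plane must be $\tau\bbH$. We have shown:

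\smallskip
$(*)$ If $x\in K\setminus N$, $V\in\mathcal V$ and $x+V\subset\Omega$, then there is a side at $x$ in a direction $\tau$ with $V\subset\tau\bbH$, and $r^{-1}\omega(x+r\,\cdot)\to\theta(x)\calH^1|_{\tau\bbR}$ with $\theta(x)<\infty$.
\smallskip

Next we prove that every cone point $x\notin N$ is conformal. Take $\tau$ and a side $\varphi_+$ from $(*)$, and put $G^r(z)=g(x+r\tau z)/r$. By \eqref{eq:lip}, $g(x+z)=O(|z|)$. So $\alpha_+=\alpha(\varphi_+)$ is finite, and the subharmonic functions $G^r$ are locally uniformly bounded, hence precompact in $L^1_{\mathrm{loc}}$. Let $U\ge0$ be a subharmonic limit along a sequence $r\to0$. By $(*)$, $\Delta U=2\pi\theta(x)\calH^1|_\bbR$, so $U-\pi\theta(x)|\Ima z|$ is harmonic on $\bbC$. By \eqref{eq:side} it equals $(\alpha_+-\pi\theta(x))\Ima z$ on $\bbH$, and hence everywhere. Thus $U$ is the function $G$ of \eqref{eq:G}, with
\[
\alpha_-=2\pi\theta(x)-\alpha_+\ge0 .
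\]
In particular, $\theta(x)>0$ and $G^r\to G$ in $L^1_{\mathrm{loc}}$. Since $G$ is continuous, Hartogs' lemma \cite[Theorem 4.1.9]{Hor} gives $G^r\le G+o(1)$ uniformly on compact sets. This is condition $(i)$ of Definition \ref{def:conformal}.

If $\alpha_-=0$, nothing more is needed. Suppose that $\alpha_->0$. We claim that the sector
\[
\Sigma_\delta=\{x+\tau z:\ \Ima z<-|\Rea z|,\ |z|<\delta\}
\]
misses $K$ for small $\delta$. If $K\subset\Gamma$, this follows from (A), because $\theta(x)>0$ forces the tangent line of $\Gamma$ at $x$ to be $\tau\bbR$. Suppose that $K$ is connected and the claim fails. Then there are points $x+r_k\tau u_k\in K$ with $r_k\to0$, $|u_k|=1$, $u_k\to u$ and $\Ima u<0$. By (D), $G^{r_k}\le C\sqrt\varepsilon$ on $B(u_k,\varepsilon)$ for large $k$ and all $\varepsilon\in(0,1)$. Hence $G(u)=0$, contradicting $\alpha_->0$. This proves the claim.

The sector $\Sigma_\delta$ is connected, and $g$ does not vanish identically on it because $\alpha_->0$. So $\Sigma_\delta\subset\Omega$. It contains $x+V'$ for some $V'\in\mathcal V$, and $(*)$ gives a side $\varphi_-$ in a direction $\tau'$ with $V'\subset\tau'\bbH$. Since $\theta(x)>0$, the limit measure in $(*)$ determines the line $\tau'\bbR=\tau\bbR$. Therefore $\tau'=-\tau$. The rate of $\varphi_-$ is finite, and by \eqref{eq:side} it equals $\alpha_-$. So $x$ is conformal.

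It remains to see that $\omega_\ac$-almost every point is a cone point. For connected $K$ this is (C). If $K\subset\Gamma$, then $\omega_\ac$-almost every $x$ lies in $K\setminus N$ and has $\theta(x)>0$. For such $x$, the functions $g(x+rz)/r$ are locally uniformly bounded, by \eqref{eq:lip}. By (A), each $z\notin L_x$ lies in an open sector with vertex $0$ whose translate to $x$ misses $K$ near $x$. If $x$ is not a cone point, this truncated sector lies in a bounded component of $\bbC\setminus K$, where $g=0$. Then $g(x+rz)/r\to0$ off $L_x$, and hence in $L^1_{\mathrm{loc}}$. Taking Laplacians gives $\theta(x)=0$, a contradiction.

\medskip
$(ii)$ Let $\limsup_{r\downarrow0}\omega(B(x,r))/r=\infty$. By \eqref{eq:lip}, $g(z)/|z-x|$ is unbounded near $x$. This function is continuous on $\bbC\setminus\{x\}$ and tends to $0$ at infinity. Let $a_k$ maximize it on $\{|z-x|\ge1/k\}$, and put $\rho_k=|a_k-x|$. Then $a_k\in\Omega$ and
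\[
\rho_k\to0,\qquad g(a_k)\to0,\qquad g(a_k)/\rho_k\to\infty .
\]
By the choice of $a_k$ and the maximum principle,
\[
g(z)\le g(a_k)\max\{1,|z-x|/\rho_k\}\qquad(z\in\bbC).
\]
Let $n=n_k=\lceil1/g(a_k)\rceil$. Passing to a subsequence, we may assume that $n_k$ is strictly increasing and that $g(a_k)<1$. Put $T_n(z)=x+\rho_kz$. Then
\begin{equation}\label{eq:record}
G_n(z)\le2\max\{1,|z|\},\qquad n\rho_k\to0 .
\end{equation}
In particular, this blow-up is tame.

Write $a_k=\psi(\xi_ne^{g(a_k)})$ with $|\xi_n|=1$, and pass to a subsequence along which $\xi_n$ converges. The maps
\begin{equation}\label{eq:tangent}
\varphi_n(w)=\psi\big(\xi_n(1-iw)\big)
\end{equation}
are univalent from $\bbH$ to $\Omega$. They converge, and the limit has rate $1$ because $g(\varphi_n(iy))=\log(1+y)$. The corresponding maps $\chi_n$ omit $0$, and $|\chi_n(iy_n)|=1$ for $y_n=n(e^{g(a_k)}-1)\to1$. By Koebe's theorems they are locally uniformly bounded, so a subsequence converges to a map $\chi$. We have $G_n(\chi_n(iy))=n\log(1+y/n)\to y$, so \eqref{eq:record} gives $2\max\{1,|\chi(iy)|\}\ge y$. Thus $\chi$ is not constant, and it is therefore univalent.

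We have constructed an approach. By Lemma \ref{lem:limit}, along a subsequence $F_n$ has two distinct points within distance $O(\rho_k)=o(1/n)$ of $x$. This rules out clock behavior at $x$.

Finally, a covering argument shows that $\omega\le Ct\,\calH^1$ on the set of $x$ with $\omega(B(x,r))\le tr$ for all $r>0$. So $\omega_\sing$ gives no mass to the set where $\limsup_{r\downarrow0}\omega(B(x,r))/r<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
The maps $w\mapsto x\pm w$ are sides at $x$, with the common rate
\[
\alpha=\lim_{y\downarrow0}g(x+iy)/y\in(0,\infty].
\]
Condition $(ii)$ says that $\alpha<\infty$. Assume this. Since $\omega$ lives on $\bbR$, $g(t+iy)$ is even in $y$ and increasing in $|y|$. By \eqref{eq:side}, for every $\varepsilon>0$,
\[
\frac{g(x+rz)}{r}\le\frac{g\big(x+r(\Rea z+i|\Ima z|+i\varepsilon)\big)}{r}\to\alpha(|\Ima z|+\varepsilon)
\]
uniformly for $|z|\le1$. So $x$ is a conformal point with $\tau=1$ and $\alpha_\pm=\alpha$. Theorem \ref{thm:point} gives $(i)$, the value of $\theta(x)$ and the step, and \eqref{eq:lip} gives $(iii)$. Conversely, $(iii)$ implies $(ii)$ by \eqref{eq:lip}. Condition $(iii)$ holds almost everywhere on $K$, by Lebesgue's differentiation theorem and because polar sets are null.

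It remains to show that $(i)$ implies $\alpha<\infty$. The step $d$ is real, and we may take $d>0$. Use the blow-up $T_n(z)=x+z/n$, and let $\lambda_n$ be as in Definition \ref{def:clock}. In what follows $n$ is large. Let $\lambda_n'$ be the next point of $\Lambda_n$ to the right of $\lambda_n$, so that $\lambda_n'-\lambda_n\to d$. The set $K_n$ contains $n(F_{4n}-x)$, which on bounded intervals is asymptotically a progression with step $d/4$. So there is
\[
\zeta_n\in K_n\cap[\lambda_n+d/3,\ \lambda_n+2d/3].
\]
With sums over $u\in\Lambda_n\setminus\{\lambda_n,\lambda_n'\}$, put
\[
\Psi_n(t)=\sum_u\log|t-u|,\qquad s_n=\sum_u(u-\zeta_n)^{-2}.
\]
The rescaled Lagrange polynomials of $\lambda_n$ and $\lambda_n'$ have modulus at most $1$ at $\zeta_n$. This gives
\[
\Psi_n(\zeta_n)\le\min\{\Psi_n(\lambda_n),\Psi_n(\lambda_n')\}+\log4 .
\]
For $t\in[\lambda_n,\lambda_n']$ and $u$ as above we have $|t-u|\le2|\zeta_n-u|$, so $\Psi_n''(t)\le-s_n/4$. Hence
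\[
\Psi_n(\zeta_n)\ge\min\{\Psi_n(\lambda_n),\Psi_n(\lambda_n')\}+\frac{s_n}8(\zeta_n-\lambda_n)(\lambda_n'-\zeta_n).
\]
So $s_n$ is bounded, and
\begin{equation}\label{eq:squares}
\sum_{u\in\Lambda_n}(u-\zeta_n)^{-2}\le C .
\end{equation}
In particular, \eqref{eq:polycount} holds with $p=2$.

Pass to a subsequence along which $\zeta_n$ converges. The maps $\varphi_n(w)=T_n\zeta_n+w$ form an approach with rate $\alpha$, and $\chi_n(w)=\zeta_n+w$. For the polynomials $P_n$ of Lemma \ref{lem:lower}, \eqref{eq:squares} gives
\[
\log|P_n(\chi_n(2i))|=\frac12\sum_{u\in\Lambda_n}\log\Big(1+\frac4{(u-\zeta_n)^2}\Big)\le2C .
\]
By \eqref{eq:lowb} with $y=2$, $\alpha$ is finite.
\end{proof}

\begin{remark}\label{rem:dust}
In the plane, no condition on $g$ alone can guarantee clock behavior at the points of an interval. Let
\[
K=[-1,1]\cup\{2^{-m}(k\pm i):\ m\in\bbN,\ k\in\bbZ,\ |k|\le2^m\}.
\]
This compact set has the same $g$ and $\omega$ as $[-1,1]$. Suppose that clock behavior holds at some $x\in(-1,1)$, with step $d$, and use $T_n(z)=x+z/n$. By \eqref{eq:BW}, a subsequence of $f_n(\lambda_n+z)$ converges to a function of exponential type that is bounded on $\bbR$. Its zeros are simple and form the set $d\bbZ\setminus\{0\}$, so it equals $e^{bz}\sin(\pi z/d)/(\pi z/d)$. Boundedness on $\bbR$ forces $d$ to be real and $b$ to be imaginary. The limit therefore tends to infinity in at least one of the two sectors $\pm2\Ima z\ge|\Rea z|$. But it is bounded by $1$ at all limit points of $K_n-\lambda_n$, and both sectors contain such points of arbitrarily large modulus. So clock behavior fails at every $x\in(-1,1)$.
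\end{remark}


\section{Proof of Theorem \ref{thm:quasi}}

We use the following standard facts (see \cite{AIM} and \cite[Chapter 5]{PomBook}). If $K$ is a quasicircle, then $\psi$ extends to a quasiconformal homeomorphism of $\bbC$. The quasiconformal homeomorphisms of $\bbC$ that fix $0$ and $i$ and obey a given dilatation bound form a family that is compact under locally uniform convergence and closed under taking inverses. Its members are bounded by $A(1+|z|)^p$, where $A$ and $p$ depend only on the dilatation bound.

\begin{proof}[Proof of Theorem \ref{thm:quasi}]
Extend $\psi$ as above, so that $g=\log^+|\psi^{-1}|$ on $\bbC$. Let $\xi_n$ be any sequence on the unit circle, indexed by an infinite set of integers. Define a blow-up by
\[
x_n=\psi(\xi_n),\qquad r_n=-i\big(\psi(\xi_n(1+1/n))-x_n\big),
\]
and define $\varphi_n$ by \eqref{eq:tangent}. The maps
\[
\chi_n(w)=T_n^{-1}\big(\psi(\xi_n(1-iw/n))\big)
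\]
are now quasiconformal homeomorphisms of $\bbC$, with a fixed dilatation bound. They fix $0$ and $i$ and are holomorphic on $\bbH$. After passing to a subsequence, $\xi_n$ converges, and $\chi_n\to\chi$, $\chi_n^{-1}\to\chi^{-1}$ locally uniformly, where $\chi$ is a homeomorphism of the same kind. Thus the maps $\varphi_n$ form an approach with rate $1$ and profile $\chi|_\bbH$. Moreover,
\begin{equation}\label{eq:Gquasi}
G_n(\chi_n(w))=n\log^+|1-iw/n|\le|w| ,
\end{equation}
so $G_n(z)\le|\chi_n^{-1}(z)|\le A(1+|z|)^p$, and the blow-up is tame. Finally,
\begin{equation}\label{eq:angles}
\chi_n^{-1}(\Lambda_n)=\big\{\,in\big(\overline{\xi_n}\,e^{it_{n,j}}-1\big):1\le j\le n\,\big\}.
\end{equation}

Suppose that $n(t_{n,j+1}-t_{n,j})\to\infty$ along some sequence $j=j_n$, and let $\xi_n$ be the midpoint of the corresponding arc of the unit circle. The distance from $0$ to the set \eqref{eq:angles} tends to infinity. Hence so does $\dist(0,\Lambda_n)$, contradicting Lemma \ref{lem:limit}$(a)$. Suppose instead that $n(t_{n,j+1}-t_{n,j})\to0$, and let $\xi_n=e^{it_{n,j}}$. Then two distinct points of \eqref{eq:angles} tend to $0$. Hence so do two distinct points of $\Lambda_n$, contradicting Lemma \ref{lem:limit}$(b)$. This proves \eqref{eq:twosided}.

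Now assume \eqref{eq:asconf}. Take $\xi_n=e^{it_{n,j}}$ for an arbitrary sequence $j=j_n$, so that $0\in\Lambda_n$. For $w\in\bbH$, the point $u_n=\xi_n(1-iw/n)$ satisfies $|u_n|-1\ge(\Ima w)/n$ and $|u_n|\to1$. Therefore
\[
\Big|\frac{\chi_n''(w)}{\chi_n'(w)}\Big|=\frac1n\Big|\frac{\psi''(u_n)}{\psi'(u_n)}\Big|
\le\frac{|u_n|-1}{\Ima w}\Big|\frac{\psi''(u_n)}{\psi'(u_n)}\Big|\to0 .
\]
So $\chi$ is affine on $\bbH$. It fixes $0$ and $i$, so it is the identity on $\overline{\bbH}$ and maps the lower half-plane onto itself. By \eqref{eq:Gquasi}, $G_n(z)\to\max\{\Ima z,0\}$ locally uniformly.

Lemma \ref{lem:flat} applies with $\alpha_+=1$, $\alpha_-=0$ and $\lambda_n=0$, and gives $\Lambda_n\to2\pi\bbZ$. Since $\chi$ is the identity on $\bbR$, the sets \eqref{eq:angles} also converge to $2\pi\bbZ$. As $in(e^{is/n}-1)\to-s$ locally uniformly in $s$, this implies $n(t_{n,j+1}-t_{n,j})\to2\pi$. Thus every sequence of gaps with $n\to\infty$ has a subsequence with this limit, which is \eqref{eq:uniform}.
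\end{proof}


\end{document}
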